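\documentclass[11pt]{article}
\usepackage{times,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\tOm}{\widetilde{\Omega}}
\DeclareMathOperator{\bias}{bias}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\var}{var}

\begin{document}
\title{Linear programs below the spectral threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Ever since Chv\'atal and Szemer\'edi \cite{CS} showed that random
formulas are hard for resolution, {\em refuting random constraint
satisfaction problems} has been a standard test for proof systems. For
the {\em sum-of-squares} (SoS) hierarchy of semidefinite programs the
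outcome is known. Take a random $k$-SAT or $k$-XOR instance, $k\ge3$,
with $n$ variables and $m=\Delta n$ constraints. Above the {\em spectral
threshold} $m\approx n^{k/2}$, constant degree suffices for {\em strong
refutation}, that is, for certifying that no assignment does noticeably
better than a random one \cite{AOW}. Below the threshold the degree
required is
\begin{equation}\label{tradeoff}
n/\Delta^{2/(k-2)},
\end{equation}
up to logarithmic factors. The upper bound is due to Raghavendra, Rao
and Schramm \cite{RRS} (see also \cite{SH}), and the lower bound, for
general predicates, to Kothari, Mori, O'Donnell and Witmer \cite{KMOW}.
Guruswami, Kothari and Manohar \cite{GKM} extended the upper bound to
{\em semirandom} instances, in which the hypergraph is arbitrary and
only the signs are random.

These upper bounds rest on eigenvalues of large matrices. Can {\em
linear programs} do as well? O'Donnell and Schramm \cite{OS} found that
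they can at the dense end of the range, at least for even $k$: the {\em
Sherali--Adams} hierarchy \cite{SA} strongly refutes random instances
with $n^{\lceil k/2\rceil+\delta}$ constraints in constant degree. They
attributed the loss for odd $k$ to the lack of a Cauchy--Schwarz
inequality. Kothari and Lin \cite{KL} have since given an approximate
inequality of this kind, together with improved bounds for semirandom
instances. We claim nothing new above the spectral threshold.

Below the threshold the question has, to our knowledge, remained open.
For $k$-SAT, Sherali--Adams inherits from resolution \cite{BKPS}
refutations of degree about $n/\Delta^{1/(k-2)}$, which is at least
$\sqrt n$ throughout this range. There is also a reason to doubt that it
can do much better. The arguments of \cite{OS} and of Hopkins, Schramm
and Trevisan \cite{HST} carry correlations along walks. They place the
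endpoints of several sampled walks in one small set of variables, where
a Sherali--Adams solution is a true distribution. The number of samples
has to exceed the inverse of the correlation. But the spectral
certificate of degree $\ell$ uses walks of length about $\ell$ in a {\em
Kikuchi graph} \cite{WEM}, and the correlation along such a walk is
exponentially small in $\ell$. {\em Sampling the walks one at a time
would therefore require exponential degree.}

{\bf This paper has two aims:
\begin{enumerate}
\item to show that linear programs nevertheless attain the exponent in
(\ref{tradeoff}), for every arity and on every hypergraph;
\item to determine the Sherali--Adams value of random Boolean constraint
satisfaction problems, for all predicates, at polynomial density and
degree.
\end{enumerate}}

Specifically,
\begin{enumerate}
\item we prove (Theorem~\ref{xor}) that degree $n^{\theta}$ strongly
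refutes semirandom $k$-XOR with $n^{\tau}$ constraints whenever
$\tau>1+(1-\theta)(k/2-1)$. The main step (Lemma~\ref{doubling}) samples
the {\em moves} from which walks are built. This fits the endpoints of
exponentially many walks into one small set of variables.
\item we extend the result to all Boolean predicates
(Theorem~\ref{csp}). For instance, a linear program of size
$\exp(n^{0.2+o(1)})$ certifies that at most a fraction $7/8+o(1)$ of
$n^{1.4}$ random 3-clauses can be satisfied. The exponent inherited from
resolution, for mere unsatisfiability, is $0.6$.
\item we conclude (Theorem~\ref{equal}) that on random instances the
Sherali--Adams and SoS relaxations of degree $n^\theta$ have
asymptotically {\em the same value}, except possibly at finitely many
critical exponents $\tau$.
\end{enumerate}

\section{Preliminaries}

The parameters $k,\theta,\tau,\epsilon,\delta$ are constants, and $n$ is
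sufficiently large. Asymptotic notation may depend on the constants, but
never on the hypergraph. The symbols $\tO$ and $\tOm$ hide powers of
$\log n$, and ``w.h.p.'' means with probability $1-o(1)$. We write
$\oplus$ for symmetric difference, $x_A=\prod_{v\in A}x_v$, and
\[
\tau_k(\theta)=1+(1-\theta)(k/2-1).
\]

\begin{definition}
A {\em Sherali--Adams solution of degree $D$} is a vector
$y=(y_A)_{A\subseteq[n]}$ such that for every $U\subseteq[n]$ with
$|U|\le D$ there is a distribution on $\{\pm1\}^U$ with $\E x_A=y_A$ for
all $A\subseteq U$. By convention $y_A=0$ when $|A|>D$.
\end{definition}

These vectors form a polytope described by $n^{O(D)}$ inequalities.

\begin{definition}
A {\em semirandom $k$-XOR instance} consists of a fixed list of
$k$-element {\em scopes} $S_1,\dots,S_m\subseteq[n]$, repetitions
allowed, and independent uniform signs $b_1,\dots,b_m$. Constraint $c$
is the equation $x_{S_c}=b_c$. We put
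\[
\bias_D=\max_y\frac1m\sum_{c=1}^m b_c\,y_{S_c},
\]
where $y$ ranges over the solutions of degree $D$. The {\em boundary} of
$T\subseteq[m]$ is $\partial T=\bigoplus_{c\in T}S_c$.
\end{definition}

Thus $0\le\bias_D\le1$, and for $D\ge k$ the linear program certifies
that no assignment satisfies more than a fraction $(1+\bias_D)/2$ of the
equations. Our first lemma removes the signs from the problem. It
replaces them by a single {\em nonnegative} function.

\begin{lemma}\label{psi}
For any scopes and any $D$ there is a function $\psi:2^{[m]}\to[0,1]$,
with $\psi(\emptyset)=1$, such that:
\begin{enumerate}
\item[(a)] $\frac1m\sum_c\psi(\{c\})\ge(\E\bias_D)^2$.
\item[(b)] $\sum_{T:\,\partial T=A}\psi(T)\le1$ for every
$A\subseteq[n]$.
\item[(c)] If $|\partial T_1\cup\dots\cup\partial T_r|\le D$, there are
jointly distributed signs $z_1,\dots,z_r$ with
$\E\prod_{j\in J}z_j=\psi(\bigoplus_{j\in J}T_j)$ for all
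$J\subseteq[r]$. In particular, for all real $\alpha_j$,
\begin{equation}\label{cs}
\Big(\sum_j\alpha_j\psi(T_j)\Big)^2\le
\sum_{j,j'}\alpha_j\alpha_{j'}\,\psi(T_j\oplus T_{j'}).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
For each $b$ fix an optimal solution $y(b)$. Let
$\varphi(T)=\E_b[b_T\,y_{\partial T}(b)]$ and $\psi=\varphi^2$. The
average of $\varphi(\{c\})$ is $\E\bias_D$, which gives (a). If
$\partial T=A$, then $\varphi(T)$ is the Fourier coefficient at $T$ of
the function $b\mapsto y_A(b)\in[-1,1]$. So (b) follows from Parseval's
identity.

For (c), draw $b$, and then draw $x$ from the distribution that $y(b)$
defines on $\bigcup_j\partial T_j$. The signs $b_{T_j}x_{\partial T_j}$
have the required moments with $\varphi$ in place of $\psi$. Let $z$ be
the coordinatewise product of two independent copies of this vector.
Inequality (\ref{cs}) says that $\sum_j\alpha_jz_j$ has nonnegative
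variance.
\end{proof}

The upper bounds use one outside result. It is the Sparsification Lemma
of Impagliazzo, Paturi and Zane \cite{IPZ}, with the polynomial
dependence on $1/\zeta$ given by Calabro, Impagliazzo and Paturi
\cite{CIP}. A $k$-CNF has at most $k$ literals in each clause.

\begin{proposition}[\cite{IPZ,CIP}]\label{sparse}
For each $k$ there is a constant $C$ with the following property. For
all $u$ and all $0<\zeta\le1/2$, every $k$-CNF on $u$ variables is
equivalent to a disjunction of at most $2^{\zeta u}$ $k$-CNFs on the
same variables, each with at most $\zeta^{-C}u$ clauses.
\end{proposition}

\section{Sherali--Adams refutes semirandom XOR}

\begin{theorem}\label{xor}
Let $k\ge2$, $0<\theta<1$ and $\tau>\tau_k(\theta)$, and put
$D=n^\theta$. Every semirandom $k$-XOR instance with at least $n^\tau$
constraints has $\E\bias_D=o(1)$. Hence $\bias_D=o(1)$ w.h.p.
\end{theorem}

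The proof takes up this section. Suppose that $\E\bias_D\ge\epsilon$ for
a constant $\epsilon>0$. We will build a graph whose walks are labelled
by sets of constraints, and show that $\psi$ is large on average on
walks of length one. We then show that it stays large when the length is
doubled. After a bounded number of doublings this contradicts
Lemma~\ref{psi}(b).

Choose $\theta'>0$ and $0<\delta<1/4$ with $\theta'+\delta<\theta$ and
$\tau_k(\theta')+2\delta<\tau$. Put
\[
\ell=\lceil n^{\theta'}\rceil,\qquad R=n/\ell,\qquad
\eta=\epsilon^2/2,\qquad\rho=\eta^2/4.
\]
Then $D\ge n^\delta\ell$ and $\ell R^{k/2}\le n^{\tau_k(\theta')}$. By
Lemma~\ref{psi}(a), at least $\eta n^\tau$ constraints have
$\psi(\{c\})\ge\eta$. Keep exactly
\[
m=\lceil n^{2\delta}\ell R^{k/2}\rceil\le n^k
\]
of these and discard all other constraints. Properties (b) and (c) of
$\psi$ are unaffected.

\subsection{Pairing the constraints}

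We first pair constraints that share variables. Such pairing is standard
in spectral refutation (see \cite{AOW}). The decomposition below follows
\cite{GKM} and Hsieh, Kothari and Mohanty \cite{HKM}.

For $1\le i\le k$ let
$\nu_i=\lceil n^\delta\max\{1,R^{k/2-i}\}\rceil$. As long as some
nonempty set $Q$ lies in the scopes of at least $\nu_{|Q|}$ remaining
constraints, choose a largest such $Q$ and remove exactly $\nu_{|Q|}$ of
these constraints. They form a {\em group} with {\em core} $Q$. At the
end at most $n\nu_1\le2n^{-\delta}m$ constraints remain. So for some $i$
the groups with cores of size $i$ contain at least $m/(2k)$ constraints.
We consider only these groups, and put $h=k-i$. Since $Q$ was always
chosen largest, for $0\le j\le h$:
\begin{equation}\label{codegree}
\begin{array}{c}
\text{any $j$ variables outside the core of a group}\\
\text{lie together in at most $\nu_{i+j}$ of its scopes.}
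\end{array}
\end{equation}

For each constraint $c$, split the $h$ variables of $S_c$ outside the
core into parts $A(c)$ and $B(c)$ of sizes $\lceil h/2\rceil$ and
$\lfloor h/2\rfloor$. As $i\ge1$, both sizes are at most $k/2$.

\begin{definition}
A {\em move} is an ordered pair $g=(c,c')$ of distinct constraints in
the same group with $\psi(\{c,c'\})\ge\rho$. We write $T(g)=\{c,c'\}$.
The two {\em sides} of $g$ are the multisets
\[
g^0=A(c)+B(c'),\qquad g^1=B(c)+A(c'),
\]
each of size $h$. The support of $g^0+g^1$ is denoted $\var(g)$.
\end{definition}

The core cancels, so $\partial T(g)$ consists of the variables of odd
multiplicity in $g^0+g^1$. When a multiset appears in an inclusion, or
as the argument of a function defined on sets, we mean its support.

Apply (\ref{cs}), with all coefficients equal to $1$, to any
$r=\lceil2/\eta^2\rceil$ constraints of a group. It gives
\[
\sum_{c\ne c'}\psi(\{c,c'\})\ge r^2\eta^2-r\ge r^2\eta^2/2.
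\]
Hence $\psi$ has average at least $2\rho$ on the ordered pairs of
distinct members of each group, and at least a fraction $\rho$ of these
pairs are moves. The number of moves is therefore
$\Omega(m\nu_i)=\Omega(n^{3\delta}\ell R^h)$. Note that $h\ge1$.
Otherwise a move would have empty boundary, which contradicts
Lemma~\ref{psi}(b) because $\psi(\emptyset)=1$.

The hypergraph may be very irregular, so we next select moves that
behave alike. For a nonempty set $Q$ of variables and a uniformly random
move $g$, put
\[
\pi(Q)=\min\big\{1,\ \ell\Pr[Q\subseteq\var(g)]
+R^{-1}\mathbf 1_{|Q|=1}\big\}.
\]
Then $\sum_Q\pi(Q)\le(4^h+1)\ell$. Let $\pi^*(Y)$ be the maximum of
$\prod_Q\pi(Q)$ over all partitions of $Y$ into blocks $Q$, with
$\pi^*(\emptyset)=1$. Adding singleton blocks shows that
\begin{equation}\label{singletons}
\pi^*(Y')\le R^{|Y\setminus Y'|}\,\pi^*(Y)
\qquad\text{for }Y'\subseteq Y.
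\end{equation}
In particular $R^{-h}\le\pi^*(g^\sigma)\le1$ for $\sigma\in\{0,1\}$. By
the pigeonhole principle there are numbers $\lambda_0,\lambda_1$ and a
set $\M$, containing a fraction $\Omega(1/\log^2n)$ of the moves, such
that
\[
\lambda_\sigma\le\pi^*(g^\sigma)\le2\lambda_\sigma
\qquad(g\in\M,\ \sigma\in\{0,1\}).
\]
Writing $M=|\M|$, we have
\begin{equation}\label{sizeM}
\tOm(n^{3\delta}\ell R^h)\le M\le n^{2k},\qquad
R^{-h}/2\le\lambda_\sigma\le1.
\end{equation}

\subsection{A base case: walks of length one}

Let $\M_\sigma(U)=\{g\in\M:g^\sigma\subseteq U\}$, and put
$d_\sigma=M\lambda_\sigma\log^{C_0}n$, where the constant $C_0$ is fixed
in the next lemma. By (\ref{sizeM}), $2\ell\le d_\sigma\le n^{3k}$.

\begin{definition}
A set $U$ of variables is {\em tame on side $\sigma$} if
$|\M_\sigma(U)|\le d_\sigma$. A constraint is {\em crowded in $U$ on
side $\sigma$} if it belongs to more than $n^{-\delta}d_\sigma/\ell$
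moves of $\M_\sigma(U)$.
\end{definition}

Shrinking $U$ preserves tameness and creates no crowded constraints.
Excluding crowded constraints will play the role of the edge deletion
step in \cite{HKM}.

\begin{lemma}\label{pool}
Let $g_1,\dots,g_\ell$ be independent uniform elements of $\M$, and let
$W=\bigcup_a\var(g_a)$. If $C_0$ is large enough, then with probability
at least $1/2$ both of the following hold:
\begin{enumerate}
\item $W$ is tame on both sides;
\item for at least $\ell/2$ indices $a$, neither constraint of $g_a$ is
crowded in $W$ on either side.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $|Y|\le h$. If $Y\subseteq W$, then $Y$ has a partition whose blocks
lie in sets $\var(g_a)$ with distinct indices $a$. Fix the partition,
ignore the blocks with $\pi(Q)=1$, and take a union bound over the
indices of the other blocks. Each of these contributes a factor
$\ell\Pr_{g\in\M}[Q\subseteq\var(g)]=\tO(\pi(Q))$. Therefore
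\begin{equation}\label{cover}
\Pr[Y\subseteq W]=\tO(\pi^*(Y)).
\end{equation}
It follows that $\E|\M_\sigma(W)|=\tO(M\lambda_\sigma)$. For large
$C_0$, Markov's inequality gives the first statement with probability
$1-o(1)$.

Now condition on $g_a$, and consider a move $g\in\M$ that shares a
constraint $c$ with it. Let $c''$ be the other constraint of $g$. The
side $g^\sigma$ consists of a part of $c$, of size $h_1\le k/2$, and a
part of $c''$, of size $h-h_1$. Suppose that $j$ variables of the second
part lie in $\var(g_a)$. By (\ref{codegree}) there are $O(\nu_{i+j})$
moves $g$ with given $h_1$ and $j$. Apply (\ref{cover}) to
$g^\sigma\setminus\var(g_a)$ and the other $\ell-1$ samples, and then
apply (\ref{singletons}). This gives
\[
\Pr[g^\sigma\subseteq W\mid g_a]=\tO(R^{h_1+j}\lambda_\sigma).
\]
Since $h_1+j\le h$ and $h_1\le k/2$,
\[
\nu_{i+j}R^{h_1+j}\le2n^\delta\max\{R^{h_1+j},R^{k/2-i+h_1}\}
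\le2n^\delta R^h.
\]
So the expected number of moves in $\M_\sigma(W)$ that share a
constraint with $g_a$ is $\tO(n^\delta R^h\lambda_\sigma)$. By
(\ref{sizeM}) this is $\tO(n^{-2\delta}d_\sigma/\ell)$. Thus $g_a$ has a
crowded constraint with probability $\tO(n^{-\delta})$. By Markov's
inequality the second statement also holds with probability $1-o(1)$.
\end{proof}

\begin{definition}
A {\em step of size $t$} is a sequence $e=(g_1,\dots,g_t)\in\M^t$ such
that, for both values of $\sigma$, the multiset
$e^\sigma=g_1^\sigma+\dots+g_t^\sigma$ is tame on side $\sigma$, and no
constraint of any $g_a$ is crowded in $e^\sigma$ on side $\sigma$. Its
{\em label} is $T(e)=\bigoplus_aT(g_a)$.
\end{definition}

\begin{lemma}\label{base}
There are a constant $\gamma>0$ and an integer $t\in[\gamma\ell,\ell]$
such that $\sum_e\psi(T(e))\ge2^{-\ell}M^t$, where $e$ ranges over the
steps of size $t$.
\end{lemma}

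\begin{proof}
Consider a sample that satisfies both statements of Lemma~\ref{pool},
and let $I$ be the set of indices in the second. Every subsequence
indexed by a nonempty $J\subseteq I$ is a step, with label
$T_J=\bigoplus_{a\in J}T(g_a)$. Since $|W|\le2h\ell\le D$,
Lemma~\ref{psi}(c) provides signs $z_a$ for the sets $T(g_a)$, and
$\E z_a\ge\rho$. Put $\beta=\rho/2$. Jensen's inequality and the bound
$\ln(1+x)\ge x-x^2$ for $|x|\le1/2$ give
\[
\sum_{J\subseteq I}\psi(T_J)\ge\sum_{J\subseteq I}\beta^{|J|}\psi(T_J)
=\E\prod_{a\in I}(1+\beta z_a)
\ge\exp\big(|I|(\beta\rho-\beta^2)\big)\ge\exp(\rho^2\ell/8).
\]
Choose $\gamma$ so that at most $\exp(\rho^2\ell/16)$ subsets of
$[\ell]$ have fewer than $\gamma\ell$ elements. Then the sets $J$ with
$|J|\ge\gamma\ell$ contribute at least $2\ell$ to the first sum. Taking
the expectation over the sample, and using $\psi\ge0$, we get
\[
\sum_{\gamma\ell\le t\le\ell}\binom{\ell}{t}M^{-t}
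\sum_{e\text{ of size }t}\psi(T(e))\ge\ell.
\]
One of the at most $\ell$ terms of the outer sum is at least $1$.
\end{proof}

Fix this $t$. Form the bipartite multigraph in which each step $e$ of
size $t$ is an edge between the multiset $e^0$ on side $0$ and the
multiset $e^1$ on side $1$. This is a variant of the Kikuchi graph of
\cite{WEM} in which $t$ moves are made at once. We call the endpoints of
its edges {\em states}. For a state $X$ on side $\sigma$ write
\[
d(X)=d_\sigma,\qquad \M(X)=\M_\sigma(X),\qquad
\kappa(X)=(d_\sigma/M)^t.
\]

\begin{lemma}\label{states}
$\sum_X\kappa(X)\le n^{o(\ell)}$.
\end{lemma}

\begin{proof}
Let $X=g_1^\sigma+\dots+g_t^\sigma$ be a state. For each $a$ take a
partition attaining $\pi^*(g_a^\sigma)$, and let $\mathcal Q$ be the set
of distinct blocks that occur. As $\pi\le1$, we have
$\prod_{Q\in\mathcal Q}\pi(Q)\ge\lambda_\sigma^t$. The sum of this
product over {\em all} families $\mathcal Q$ is
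$\prod_Q(1+\pi(Q))=2^{O(\ell)}$. So at most
$2^{O(\ell)}\lambda_\sigma^{-t}$ families arise. The family determines
the support of $X$, and at most $2^{ht}$ multisets of size $ht$ have a
given support. Hence side $\sigma$ has at most
$2^{O(\ell)}\lambda_\sigma^{-t}$ states. Each of them has
$\kappa(X)=\lambda_\sigma^t(\log n)^{C_0t}$.
\end{proof}

A {\em walk} $w$ of length $L$ is a sequence of states $X_0,\dots,X_L$
together with steps joining consecutive states. Its label $T(w)$ is the
symmetric difference of the labels of its steps. The inner states
cancel, so
\begin{equation}\label{boundary}
\partial T(w)=\{v:\ v\text{ has odd multiplicity in }X_0+X_L\}.
\end{equation}
Give $w$ the weight $\omega(w)=\prod_{0\le j<L}d(X_j)^{-t}$. We will
often generate $w$ from $X_0$ by choosing its $tL$ moves in order. Each
move of the $j$th step comes from the set $\M(X_{j-1})$, which has at
most $d(X_{j-1})$ elements, and contributes a factor $1/d(X_{j-1})$ to
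the weight. In particular, the walks of length $L$ from a given state
have total weight at most $1$. Define
\[
f_L(X)=\sum_{w}\omega(w)\,\psi(T(w)),\qquad
F(L)=\sum_X\kappa(X)f_L(X),
\]
where the first sum is over the walks of length $L$ from $X$.
Lemma~\ref{base} shows that
\begin{equation}\label{F1}
F(1)\ge2^{-\ell}.
\end{equation}

\subsection{Doubling the length of a walk}

A set $U$ that is slightly larger than a state need not be anywhere near
tame. The next lemma gets around this at a cost of $2^{O(\ell)}$ in
probability. It is in the spirit of the hypergraph container theorems
\cite{BMS,ST}, and we derive it from Proposition~\ref{sparse}.

\begin{lemma}\label{container}
Let $\sigma\in\{0,1\}$, let $u$ be an integer with $2t\le u\le n$, and
let $|U|\le u$. There is a random set $\C\subseteq\M$, always of size
$O(d_\sigma(u/t)^{C+1}\log n)$, such that
\[
\Pr[\M_\sigma(Y)\subseteq\C]\ge\exp(-3t)
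\]
for every $Y\subseteq U$ that is tame on side $\sigma$.
\end{lemma}

\begin{proof}
Enlarge $U$ to size $u$, and write $d=d_\sigma$. Identify subsets of $U$
with assignments to $u$ Boolean variables. For a $k$-CNF $\Phi$ on these
variables, let $\C(\Phi)$ be the union of the sets $\M_\sigma(Y)$ over
all $Y$ that satisfy $\Phi$.

Let $\Lambda$ contain each move of $\M_\sigma(U)$ independently with
probability $t/d\le1/2$. The condition ``$g^\sigma\not\subseteq Y$ for
all $g\in\Lambda$'' is a $k$-CNF $\Phi_\Lambda$, satisfied by
$Y=\emptyset$. By Proposition~\ref{sparse} with $\zeta=t/u$, it is a
disjunction of at most $2^t$ {\em pieces}, each with at most
$N=(u/t)^Cu$ clauses. Every piece $\Phi$ implies $\Phi_\Lambda$, so
$\C(\Phi)\cap\Lambda=\emptyset$.

Call $\C(\Phi)$ {\em large} if it has more than $(d/t)(2kN\ln n+3t)$
elements. A fixed large set misses $\Lambda$ with probability at most
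$n^{-2kN}\exp(-3t)$, and there are at most $n^{2kN}$ formulas with at
most $N$ clauses. So, except with probability $\exp(-3t)$, no piece
$\Phi$ has a large $\C(\Phi)$. Choose a piece $\Phi$ uniformly at
random. Let $\C=\C(\Phi)$ if this set is not large, and $\C=\emptyset$
otherwise.

A tame $Y$ satisfies $\Phi_\Lambda$, and hence some piece, with
probability at least $(1-t/d)^d\ge\exp(-2t)$. Therefore
\[
\Pr[\M_\sigma(Y)\subseteq\C]\ge
\big(\exp(-2t)-\exp(-3t)\big)2^{-t}\ge\exp(-3t).\qedhere
\]
\end{proof}

If (\ref{cs}) held without the restriction on boundaries, we could apply
it to all walks from a state at once. The following substitute has a
worse exponent, but it has no additive error.

\begin{lemma}\label{doubling}
For every constant $L$ there is a constant $q$ such that
\[
F(2L)\ge n^{-o(\ell)}F(L)^{2q}.
\]
\end{lemma}

\begin{proof}
Put $r_0=1$ and $r_j=(C+1)r_{j-1}+2$. Choose an integer $q\ge2$ so large
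that $K=\lceil n^{3k/q}\rceil$ satisfies $2K^{r_L}\le n^\delta$.

Fix a state $X$. Below, $w$ and $w'$ range over the walks of length $L$
from $X$. Let
\[
f'(X)=\sum_{w,w'}\omega(w)\omega(w')\,\psi(T(w)\oplus T(w')).
\]
The $j$th step of every such walk leaves from the same side, which we
call $\sigma_j$. Put $p_j=(t/d_{\sigma_j})^{1-1/q}$, so that
$p_jd_{\sigma_j}\le Kt$.

\medskip\noindent{\bf Sampling.}
Let $Z_1,\dots,Z_L$ be independent random subsets of $\M$, where $Z_j$
contains each move independently with probability $p_j$. Let $U_0$ be
the support of $X$. For $j=1,\dots,L$ do the following.
\begin{enumerate}
\item Using fresh randomness, draw $\C_j$ from Lemma~\ref{container}
with $\sigma=\sigma_j$, $U=U_{j-1}$ and $u=K^{r_{j-1}}t$.
\item Let $E_j=\C_j\cap Z_j$ if this set has at most $2(t+p_j|\C_j|)$
elements, and let $E_j=\emptyset$ otherwise.
\item Let $U_j$ be the union of the sides $g^{1-\sigma_j}$ over
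$g\in E_j$.
\end{enumerate}
The first instruction makes sense because $|U_j|\le K^{r_j}t$ always.
Indeed $|U_0|\le ht\le Kt$, and inductively
\[
|U_j|\le2h(t+p_j|\C_j|)=O\big(tK^{(C+1)r_{j-1}+1}\log n\big)
\le K^{r_j}t.
\]
In particular $|U_0\cup U_L|\le n^\delta\ell\le D$.

Say that $w$ {\em survives} if, for every $j$, all moves of its $j$th
step lie in $E_j$. Its last state then lies in $U_L$, so
$\partial T(w)\subseteq U_0\cup U_L$ by (\ref{boundary}). Let $G_j(w)$
be the set of distinct moves in the $j$th step of $w$, and put
\[
\xi_w=\mathbf 1[w\text{ survives}]\prod_jp_j^{-|G_j(w)|}.
\]
For every outcome of the sampling we may apply (\ref{cs}) to the
surviving walks:
\begin{equation}\label{local}
\Big(\sum_w\omega(w)\xi_w\psi(T(w))\Big)^2\le
\sum_{w,w'}\omega(w)\omega(w')\,\xi_w\xi_{w'}\,\psi(T(w)\oplus T(w')).
\end{equation}

\medskip\noindent{\bf The first moment.}
Condition on an outcome of the first $j-1$ rounds in which $w$ has
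survived so far. Its state $X_{j-1}$ is tame and lies in $U_{j-1}$, so
$G_j(w)\subseteq\C_j$ with probability at least $\exp(-3t)$.
Independently, $G_j(w)\subseteq Z_j$ with probability $p_j^{|G_j(w)|}$.
Given $\C_j$ and the latter event, $|\C_j\cap Z_j|$ has mean at most
$t+p_j|\C_j|$. So $E_j=\C_j\cap Z_j$ with conditional probability at
least $1/2$. Hence
\[
\E\xi_w\ge(\exp(-3t)/2)^L=2^{-O(\ell)}.
\]
By Jensen's inequality, the left side of (\ref{local}) has expectation
at least $2^{-O(\ell)}f_L(X)^2$.

\medskip\noindent{\bf The second moment.}
If $w$ and $w'$ both survive, then $G_j(w)\cup G_j(w')\subseteq Z_j$ for
all $j$. Therefore
\[
\E\,\xi_w\xi_{w'}\le H(w,w'):=\prod_jp_j^{-|G_j(w)\cap G_j(w')|}.
\]
By the choice of $p_j$,
\[
H(w,w')^{q/(q-1)}=\prod_j(d_{\sigma_j}/t)^{|G_j(w)\cap G_j(w')|}.
\]
Fix $w$ and generate $w'$ move by move. For a move in the $j$th step
there are at most $d=d_{\sigma_j}$ choices, each of weight $1/d$. At
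most $t$ of them lie in $G_j(w)$, and each of those multiplies the last
product by at most $d/t$. So the sum over this move contributes a factor
of at most $(d+t\cdot d/t)/d=2$. Consequently
\[
\sum_{w,w'}\omega(w)\omega(w')H(w,w')^{q/(q-1)}\le2^{tL}.
\]
Now use H\"older's inequality and $0\le\psi^q\le\psi$. The right side of
(\ref{local}) has expectation at most $2^{tL}f'(X)^{1/q}$. Comparing the
two sides gives
\begin{equation}\label{pointwise}
f'(X)\ge2^{-O(\ell)}f_L(X)^{2q}.
\end{equation}

\medskip\noindent{\bf Summing over states.}
Traversing $w$ backwards and then $w'$ gives a walk of length $2L$ with
midpoint $X$ and label $T(w)\oplus T(w')$. Every walk of length $2L$
arises exactly once in this way. Its coefficient in $F(2L)$ is $M^{-t}$
times the product of $d(\cdot)^{-t}$ over its inner states, and this
equals $\kappa(X)\omega(w)\omega(w')$. Thus
$F(2L)=\sum_X\kappa(X)f'(X)$. By (\ref{pointwise}) and Jensen's
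inequality,
\[
F(2L)\ge2^{-O(\ell)}F(L)^{2q}\Big(\sum_X\kappa(X)\Big)^{1-2q}.
\]
Lemma~\ref{states} completes the proof.
\end{proof}

\subsection{Why long walks give a contradiction}

\begin{lemma}\label{long}
If $L\ge(2k+4)/\delta$ is a constant, then $F(L)\le n^{-t+o(\ell)}$.
\end{lemma}

\begin{proof}
Fix a state $X$ and a set $T$ of at most $2tL$ constraints. We bound the
total weight of the walks $w$ of length $L$ from $X$ with $T(w)=T$.

Call a move of such a walk {\em fresh} if neither of its constraints
lies in $T$ or occurs in an earlier move. Call it {\em old} otherwise. A
constraint outside $T$ occurs an even number of times in $w$. So both
constraints of a fresh move occur again later, necessarily in old moves.
Different fresh moves share no constraint. It follows that at least half
of the $tL$ moves are old.

Fix the positions of the old moves, in one of at most $2^{tL}$ ways, and
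generate $w$ move by move. The choices for a fresh move have total
weight at most $1$. An old move contains one of at most $4tL$
constraints that are already known. By the definition of a step, that
constraint is not crowded in the current state. So the choices for an
old move have total weight at most
$4tL\cdot n^{-\delta}/\ell\le4Ln^{-\delta}$. Hence
\[
\sum_{w:\,T(w)=T}\omega(w)\le2^{tL}(4Ln^{-\delta})^{tL/2}
\le2^{O(t)}n^{-(k+2)t}.
\]

By (\ref{boundary}), the labels of the walks from $X$ have at most
$n^{ht}\le n^{kt}$ different boundaries. By Lemma~\ref{psi}(b), the sum
of $\psi(T)$ over all these labels is at most $n^{kt}$. Therefore
$f_L(X)\le n^{-t}$ for every $X$, and Lemma~\ref{states} gives the
result.
\end{proof}

\subsection{Completing the proof}

Let $L_*$ be the least power of two with $L_*\ge(2k+4)/\delta$. By
(\ref{F1}), $F(1)\ge n^{-o(\ell)}$. Apply Lemma~\ref{doubling} with
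$L=1,2,4,\dots,L_*/2$. The number of applications and all the exponents
$q$ are constants, so $F(L_*)\ge n^{-o(\ell)}$. But Lemma~\ref{long}
gives $F(L_*)\le n^{-\gamma\ell+o(\ell)}$. This contradiction shows that
$\E\bias_D<\epsilon$ for all large $n$, whatever the scopes. As
$\epsilon$ was arbitrary, $\E\bias_D=o(1)$. The last assertion of
Theorem~\ref{xor} follows from Markov's inequality.\qed

\section{Linear and semidefinite relaxations of general constraint
satisfaction problems}

We now pass from XOR to an arbitrary nonconstant predicate
$P:\{\pm1\}^k\to\{0,1\}$, using the Fourier reduction of Allen,
O'Donnell and Witmer \cite{AOW}.

\begin{definition}
An instance of $\mathrm{CSP}(P)$ is a list of $m$ constraints of the
form $P(b_1x_{v_1},\dots,b_kx_{v_k})=1$, where $v_1,\dots,v_k$ are
distinct. It is {\em semirandom} if the tuples of variables are fixed
arbitrarily and all $km$ signs are independent and uniform. It is {\em
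random} if the tuples are independent and uniform as well. Its {\em
Sherali--Adams value of degree $D$} is the maximum, over solutions of
degree $D$, of the average probability that a constraint holds under the
distribution on its variables.
\end{definition}

A distribution on $\{\pm1\}^k$ is {\em $s$-wise uniform} if all its
marginals on $s$ coordinates are uniform. Let $\opt_s(P)$ be the maximum
of $\E_\mu P$ over such distributions $\mu$. In particular $\opt_k(P)$
is the probability that a uniform assignment satisfies $P$.

\begin{theorem}\label{csp}
Let $2\le s\le k$, $0<\theta<1$ and $\tau>\tau_s(\theta)$. W.h.p.\ a
semirandom instance of $\mathrm{CSP}(P)$ with $m\ge n^\tau$ constraints
has Sherali--Adams value of degree $n^\theta$ at most $\opt_s(P)+o(1)$.
\end{theorem}

\begin{proof}
Given a solution $y$, choose a constraint uniformly, draw its variables
according to $y$, and let $\mu$ be the distribution of
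$(b_1x_{v_1},\dots,b_kx_{v_k})$. The value of $y$ is $\E_\mu P$. Write
the density of $\mu$ with respect to the uniform distribution as
$f(z)=\sum_{I\subseteq[k]}\widehat f(I)z_I$.

For $1\le|I|\le s$, each of $\widehat f(I)$ and $-\widehat f(I)$ is the
objective function, evaluated at $y$, of a semirandom $|I|$-XOR instance
with $m$ constraints. If $|I|\ge2$, Theorem~\ref{xor} applies to it,
since $\tau_{|I|}(\theta)\le\tau_s(\theta)$. If $|I|=1$ and variable $v$
occurs $m_v$ times in that position, the expected bias is at most
$\frac1m\sum_v\sqrt{m_v}\le\sqrt{n/m}=o(1)$. So there is $\alpha=o(1)$
such that w.h.p., for all $y$ simultaneously,
$\sum_{1\le|I|\le s}|\widehat f(I)|\le\alpha$. Then
\[
f^*(z)=\frac1{1+\alpha}\Big(f(z)+\alpha-
\sum_{1\le|I|\le s}\widehat f(I)z_I\Big)
\]
satisfies $f^*\ge f/(1+\alpha)\ge0$, and it is the density of an
$s$-wise uniform distribution. Hence
$\E_\mu P\le(1+\alpha)\opt_s(P)$.
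\end{proof}

On random instances this matches the following lower bound. It is stated
in \cite{KMOW} in terms of $\delta_P(s)=1-\opt_s(P)$.

\begin{proposition}[{\cite[Theorem 1.1]{KMOW}}]\label{kmow}
Let $2\le s\le k$. W.h.p.\ on a random instance of $\mathrm{CSP}(P)$
with $\Delta n$ constraints, the SoS relaxation of degree
$\tOm(n/\Delta^{2/(s-1)})$ has value at least $\opt_s(P)-o(1)$.
\end{proposition}

\begin{theorem}\label{equal}
Let $k\ge2$, $0<\theta<1$ and $\tau>1$, with
$\tau\notin\{\tau_3(\theta),\dots,\tau_k(\theta)\}$. Let $s\le k$ be the
largest integer with $\tau_s(\theta)<\tau$. W.h.p.\ on a random instance
of $\mathrm{CSP}(P)$ with $\lceil n^\tau\rceil$ constraints, the
Sherali--Adams and SoS relaxations of degree $n^\theta$ both have value
$\opt_s(P)\pm o(1)$.
\end{theorem}

\begin{proof}
As $\tau_2(\theta)=1$, we have $s\ge2$. A nonnegative function of $D$
Boolean variables is the square of a polynomial of degree at most $D$.
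So the SoS value of degree $2D$ is at most the Sherali--Adams value of
degree $D$. Both upper bounds now follow from Theorem~\ref{csp}, applied
with a slightly smaller $\theta$.

If $s=k$, the uniform distribution on assignments gives both lower
bounds. If $s<k$, then $\tau<\tau_{s+1}(\theta)$, which is equivalent to
$\theta<1-2(\tau-1)/(s-1)$. Proposition~\ref{kmow} therefore applies to
SoS of degree $2n^\theta$, and this gives both lower bounds.
\end{proof}

For $k$-SAT and $k$-XOR we have $\opt_{k-1}(P)=1$. So for $k\ge3$ the
exponent in Theorem~\ref{xor} is optimal. At a fixed density
$m=n^\tau$ with $1<\tau<k/2$, the Sherali--Adams value drops from
$1-o(1)$ to that of a random assignment as the exponent of the degree
passes $(k-2\tau)/(k-2)$.

\section{Discussion}

Our results concern exponents. The proof loses a factor $n^\delta$ in
both density and degree, for an arbitrary constant $\delta>0$, whereas
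the spectral bounds lose at most logarithmic factors. In particular we
do not obtain a faster refutation algorithm. For $k=2$ some loss is
unavoidable. On random regular graphs of large constant degree an
eigenvalue certifies that the maximum cut is close to $1/2$, while
Sherali--Adams needs degree $n^{\Omega(1)}$ to do so \cite{CMM}. We do
not know whether, for $k\ge3$ and $1<\tau<k/2$, the degrees required by
the two hierarchies agree up to a polylogarithmic factor.

In summary: {\bf the exponent in the trade-off between density and
degree for refuting random and semirandom constraints does not depend on
global positive semidefiniteness. Consistent local distributions already
achieve it.}

\end{document}
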